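\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\Zz{\mathbb{Z}}
\def\Nn{\mathbb{N}}
\def\Qq{\mathbb{Q}}
\def\Lie{\mathfrak{g}}
\def\U{\mathbf{U}}
\def\B{\widehat{B}(\infty)}
\def\Sym{\operatorname{Sym}}
\def\ord{\operatorname{ord}}
\def\eps{\varepsilon}
\def\te{\tilde{e}}
\begin{document}
\title{Loop crystals and global bases of quantum loop algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lie$ be a Kac--Moody algebra which is symmetric, or of finite or affine type. We prove that the Drinfeld positive part of its quantum loop algebra has a crystal base and a global basis. This includes the quantum toroidal algebras. The crystal has one Kashiwara operator for each loop generator $e_{i,k}$, $k\in\Zz$, and we compute it completely: its vertices are all rigged configurations, with arbitrary integers as riggings. It is connected and contains Kashiwara's crystal $B(\infty)$. The proofs rest on a Plancherel formula for the standard bilinear form.
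\end{abstract}
\maketitle

\section*{Introduction}

By the work of Lusztig (\cite{L}) and Kashiwara (\cite{Ka}), the positive part of a quantum Kac--Moody algebra has a canonical basis, on which the leading terms of the Chevalley generators are described by a crystal. Quantum loop algebras entered this picture through Hall algebras of curves (\cite{Kap}, \cite{BK}). Using weighted projective lines, Schiffmann (\cite{Sc}) constructed canonical bases attached to the loop algebras of some star-shaped Kac--Moody algebras.

Pouchin (\cite{P1}, \cite{P2}) then found on the irreducible components of the global nilpotent cone a structure which he called a loop crystal. For $\mathbb{P}^1$ it has one operator for each root $\alpha_1+k\delta$. He pointed out that no such structure was known on the canonical basis itself. He also suggested that there should be a general notion of loop crystal, built from the case of $\widehat{sl}_2$, together with loop global bases.

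In this article we construct such a theory for the Drinfeld positive part $\U$ of the quantum loop algebra of a Kac--Moody algebra $\Lie$. The Dynkin diagram need not be star-shaped or simply laced. Our only assumption, condition $(*)$ below, holds for all symmetric, finite and affine Cartan matrices. We prove that the standard form on $\U$ is positive definite, and is given by an explicit sum of integrals (Theorem \ref{plancherel}). We deduce that $\U$ has an integral, bar-invariant and almost orthonormal basis $\{G(\nu)\}$, unique up to signs (Theorem \ref{global}). It is indexed by the set $\B$ of all rigged configurations. Our main result (Theorem \ref{main}) is that for every vertex $i$ and every $k\in\Zz$
\[
q_i^{\eps_{i,k}(\nu)}\,e_{i,k}\,G(\nu)\ \in\ \pm G(\te_{i,k}\nu)+\sum_{\nu'}q\Zz[q]\,G(\nu'),
\]
where the integer $\eps_{i,k}(\nu)$ and the injection $\te_{i,k}:\B\to\B$ are given by a short combinatorial rule. Moreover the basis is adapted to a natural filtration of $\U$ attached to each pair $(i,k)$.

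The operators with $k=0$ generate a copy of $B(\infty)$. When $\Lie$ is simply laced they are the operators of Schilling (\cite{Sch}) and Salisbury--Scrimshaw (\cite{SS1}), so the rigged configuration model of $B(\infty)$ is derived here from the algebra. The configurations lying outside that model account for the rest of the loop algebra.

The closest earlier result is due to Cautis (\cite{C}, building on \cite{CW}). He obtains a dual canonical basis of the preprojective $K$-theoretic Hall algebra of a quiver from the simple objects of a monoidal category. As far as we know, the Plancherel formula in higher rank, the characterization of a basis by the form, and the determination of the crystal are new even in the simply laced case. Crystal-like bases of a different kind, for reduced imaginary Verma modules, appear in \cite{CFM}.

Several of our tools are borrowed. We use the shuffle realization of $\U$ (\cite{E}). Specialization to strings goes back to \cite{FS}; see also \cite{AK}, and \cite{JN} for integral forms defined by divisibility. For $\Lie=sl_2$ our contour argument is that of \cite{BCPS}, and contour shifts combined with wheel conditions are used in \cite{N1}. The elements of Section \ref{secglobal} are modelled on the loadings of \cite{W}, and Section \ref{secmain} uses framing vertices as in \cite{CB}.

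Section 1 defines $\U$, and Section 2 studies its specializations to strings. The Plancherel formula is proved in Section 3. In Section 4 we define the loop crystal and compute the generators at $q=0$. The global basis is constructed in Section 5. The last section contains the main theorem and its consequences.

\section{The quantum loop algebra}

\subsection{}
Let $\Lie$ be a symmetrizable Kac--Moody algebra with simple roots $\alpha_i$, $i\in I$. Put $c_{ij}=(\alpha_i,\alpha_j)$, normalized so that the $d_i=c_{ii}/2$ are positive integers. For $i\neq j$ the integer $c_{ij}\leq 0$ is divisible by $d_i$ and by $d_j$. We assume:
\begin{equation}\tag{$*$}
\text{if $c_{ij}\neq0$, then one of $d_i,d_j$ divides the other.}
\end{equation}
Let $K=\Qq(q)$, and let $A\subset K$ be the ring of functions regular at $q=0$. We write $q_i=q^{d_i}$, and $[l]_i!$ for the symmetric quantum factorial in $q_i$.

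To $\beta=\sum\beta_i\alpha_i$, with $\beta_i\in\Nn$, we attach variables $z_a$ with colours $i_a\in I$, exactly $\beta_i$ of them having colour $i$. Set $c_{ab}=c_{i_ai_b}$ and
\[
\zeta_{ab}=\zeta(z_a,z_b)=\frac{z_a-q^{-c_{ab}}z_b}{z_a-z_b}.
\]
Rational functions which are symmetric in the variables of each colour form an algebra for the shuffle product
\[
(RR')(z)=\sum_{X\sqcup Y}R(z_X)\,R'(z_Y)\prod_{a\in X,\,b\in Y}\zeta_{ab}.
\]
Let $\U=\bigoplus\U_\beta$ be the $K$-subalgebra generated by the elements $e_{i,k}=z^k$ of weight $\alpha_i$, for $i\in I$ and $k\in\Zz$. Thus $\U_\beta$ is spanned by the functions
\begin{equation}\label{words}
\Sym\Big(P\prod_{a<b}\zeta_{ab}\Big),
\end{equation}
where $P$ is a Laurent polynomial, $<$ is a total order on the variables, and $\Sym$ is the sum over the permutations preserving colours.

The series $e_i(z)=\sum e_{i,k}z^{-k}$ satisfy Drinfeld's relation
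\[
(z-q^{c_{ij}}w)\,e_i(z)e_j(w)=(q^{c_{ij}}z-w)\,e_j(w)e_i(z),
\]
and $\U$ is the Drinfeld positive part of the quantum loop algebra, taken modulo the radical of its standard form. For explicit defining relations, which we do not need, see \cite{N2}.

The substitutions $q\mapsto q^{-1}$ and $z\mapsto z^{-1}$ both turn $\zeta_{ab}$ into $\zeta_{ba}$, up to a power of $q$. So they preserve $\U$. We denote them by $R\mapsto\overline{R}$ and $R\mapsto\sigma R$.

\subsection{}
Choose a total order $\prec$ on $I$. To $R\in\U_\beta$ we associate
\[
r=R\prod_{i_a\prec i_b}(z_a-z_b),\qquad
F=\frac{R}{\prod_{i_a\prec i_b}\zeta_{ab}}=\frac{r}{\prod_{i_a\prec i_b}(z_a-q^{-c_{ab}}z_b)}.
\]
We write $r(R)$ and $F(R)$ when necessary. Let $\Delta$ be the product of the Vandermonde determinants of the different colours. For the element \eqref{words} we have
\begin{equation}\label{numer}
r=\pm\Sym(PQ_</\Delta),\qquad Q_<=\prod_{a<b}(z_a-q^{-c_{ab}}z_b).
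\end{equation}
So $r$ is always a Laurent polynomial.

Let $E_{i,k}$ be left multiplication by $e_{i,k}$. If $z$ is a variable of colour $i$, let $E^*_{i,k}R$ be the coefficient of $z^k$ in the expansion at $z=\infty$ of
\[
R\Big/\prod_{z_b\neq z}\zeta(z,z_b).
\]
We put $E_{i,k}^*R=0$ if $\beta_i=0$. The expansion of $\zeta(z_b,z)/\zeta(z,z_b)$ has polynomial coefficients, so \eqref{words} shows that $E^*_{i,k}$ preserves $\U$.

If $i$ is the first colour for $\prec$, then $E_{i,k}$ and $E_{i,k}^*$ act on $F$ by the same formulas as on $R$, except that only the factors $\zeta$ between variables of colour $i$ are kept. This is how we reduce computations to $\widehat{sl}_2$.

\section{Strings}

\subsection{}
A \emph{string} $p$ has a colour $i_p\in I$ and a length $l_p\geq1$. A \emph{shape} $\lambda$ of weight $\beta$ is a finite multiset of strings with $\sum l_p\alpha_{i_p}=\beta$. Two strings are \emph{alike} if they have the same colour and length, and $W_\lambda$ is the group which permutes alike strings. For a string of colour $i$ and length $l$ put
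\[
S_p=\{d_i(1-l),\ d_i(3-l),\ \ldots,\ d_i(l-1)\}.
\]
Give each string a variable $w_p$. Let $r_\lambda$ and $F_\lambda$ be obtained from $r$ and $F$ by specializing the variables $z_a$ to the $q^sw_p$, with $p\in\lambda$ and $s\in S_p$, respecting colours. These functions are $W_\lambda$-invariant.

For two strings define the even function
\[
m(e)=m_{pp'}(e)=\#\{(s,s')\in S_p\times S_{p'}\mid s'-s=e\}.
\]

\begin{prop}\label{wheel}
Let $R\in\U$. Let $p,p'\in\lambda$ have colours $i\neq j$, and put $h=-c_{ij}$. For every $e\in\Zz$, the polynomial $r_\lambda$ is divisible by $(w_{p'}-q^ew_p)^{m(|e|+h)}$.
\end{prop}

We start with a lemma. It is the only place where $(*)$ is used.

\begin{lem}\label{unimodal}
For $e\geq0$ we have $m(e-h)\geq m(e+h)$.
\end{lem}

\begin{proof}
We may assume that $h>0$ and $d_i\mid d_j$. Put $\rho=\max S_p$. For $s'\in S_{p'}$, we have $s'-(e\pm h)\in S_p$ if and only if $|s'-(e\pm h)|\leq\rho$ and a congruence modulo $2d_i$ holds. This congruence depends neither on $s'$ nor on the sign. So either both numbers vanish, or
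\[
m(e+h)=|S_{p'}\cap Y|,\qquad m(e-h)=|S_{p'}\cap(Y-2h)|,
\]
where $Y=(S_{p'}+2d_j\Zz)\cap[e+h-\rho,e+h+\rho]$ is nonempty. The centre of the progression $Y$ is $y+h$, with $y\in d_j\Zz$ and $|y-e|<d_j$. Hence $y\geq0$. So the centre of $Y-2h$ is at least as close as that of $Y$ to the centre $0$ of $S_{p'}$, and its overlap with $S_{p'}$ is at least as large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wheel}]
The specialization of $\Delta$ is prime to $w_{p'}-q^ew_p$. By \eqref{numer} it is enough to prove the divisibility for each $Q_<$. If $Q_<$ does not specialize to zero, then inside each string the variable with the larger exponent $s$ comes first for $<$.

Put $w_{p'}=q^ew_p$. The variables of $p$ now have exponents in $S_p$, and those of $p'$ in $S_{p'}+e$. Let
\[
X_\pm=\{s\in S_p\mid s\pm h\in S_{p'}+e\}.
\]
Take $s\in X_+$ and $s'\in X_-$ with $s\leq s'\leq s+2h$. Let $a,a'$ be the corresponding variables of $p$, and let $b,b'$ be the variables of $p'$ with exponents $s+h$ and $s'-h$. Then $a'\leq a$ and $b\leq b'$. So we cannot have both $a<b$ and $b'<a'$. Hence $Q_<$ contains one of the vanishing factors $z_b-q^hz_a$ and $z_{a'}-q^hz_{b'}$.

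Suppose that $X_+$ and $X_-$ are nonempty. They lie in one class modulo $2\operatorname{lcm}(d_i,d_j)$, a number which divides $2h$. They have the form $Y_1\cap Y_2$ and $Y_1\cap(Y_2+2h)$ for two intervals $Y_1,Y_2$ of this class. Therefore $0\leq\min X_--\min X_+\leq2h$. Pairing their elements in increasing order, we find
\[
\min(|X_+|,|X_-|)=\min(m(e-h),m(e+h))
\]
vanishing factors. By Lemma \ref{unimodal} this number is $m(|e|+h)$.
\end{proof}

\subsection{}
For $i_p\prec i_{p'}$ put $x=w_{p'}/w_p$. Up to a power of $w_p$, the pair $p,p'$ contributes $\prod_e(1-q^ex)^{m(e-h)}$ to the denominator of $F_\lambda$. The factors with $e\leq0$ cancel by the proposition. This gives:

\begin{cor}\label{poles}
The function $F_\lambda$ is a Laurent polynomial divided by a product of factors $1-q^ew_{p'}/w_p$, with $e>0$ and $i_p\prec i_{p'}$.
\end{cor}

If we exchange two consecutive colours $i\prec j$, then $F_\lambda$ is multiplied, for each pair $p,p'$ of these colours, by
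\begin{equation}\label{swap}
\prod_{a\in p,\,b\in p'}\frac{\zeta_{ab}}{\zeta_{ba}}=\prod_e\Big(\frac{1-q^ex}{q^e-x}\Big)^{m(e-h)}=(-x)^{-N(p,p')}+O(q),
\end{equation}
where
\[
N(p,p')=\sum_{s\in S_p,\,s'\in S_{p'}}\operatorname{sgn}(s'-s-c_{ij}).
\]
The product \eqref{swap} has modulus $1$ for real $q$ and $|x|=1$. We have $N(p,p')=0$ if $c_{ij}=0$. For adjacent colours in a simply laced diagram, $N(p,p')=\min(l_p,l_{p'})$.

\subsection{}
Let $i$ be the first colour. For a variable $z$ and a string $p$ of length $l$, both of colour $i$, telescoping gives
\begin{equation}\label{tele}
\prod_{b\in p}\zeta(z,z_b)=\frac{1-q_i^{-l-1}w_p/z}{1-q_i^{l-1}w_p/z}.
\end{equation}
When $E_{i,k}R$ is specialized to a shape $\mu$, a term of the shuffle sum vanishes unless the variable of $e_{i,k}$ has the largest exponent in its string. Hence
\begin{multline}\label{pieri}
F_\mu(E_{i,k}R)=\sum_p(q_i^lw_p)^k\,\frac{1-q_i^{-2l-2}}{1-q_i^{-2}}
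\prod_{p'\neq p}\frac{1-q_i^{-l-l'-1}w_{p'}/w_p}{1-q_i^{l'-l-1}w_{p'}/w_p}\\
\times F_{\mu-p}(R)\big|_{w_p\mapsto q_i^{-1}w_p}.
\end{multline}
Here $p,p'$ run over the strings of colour $i$ in $\mu$, their lengths are $l+1$ and $l'$, and $\mu-p$ is obtained by shortening $p$ to length $l$ (deleting it if $l=0$).

\section{The Plancherel formula}

For a given colour $i$ put
\[
\gamma_l=q_i^{l(l-1)}\frac{(1-q_i^2)^l}{1-q_i^{2l}},\qquad\theta_n(x)=(1-q_i^nx)(1-q_i^nx^{-1}).
\]
For two strings of colour $i$ and lengths $l,l'$, telescoping once more gives
\begin{equation}\label{pair}
\rho_{pp'}:=\prod_{a\in p,\,b\in p'}\frac1{\zeta_{ab}\zeta_{ba}}
=q_i^{2ll'+2\min(l,l')}\,\frac{\theta_{|l-l'|}(w_{p'}/w_p)}{\theta_{l+l'}(w_{p'}/w_p)}.
\end{equation}
Let $\rho_\lambda$ be the product of the $\gamma_{l_p}$ over all strings, and of the $\rho_{pp'}$ over all unordered pairs of strings of equal colour. It is nonnegative when $0<q<1$ and all $|w_p|=1$.

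\begin{thm}\label{plancherel}
There is a unique $K$-bilinear form on $\U$ such that the $\U_\beta$ are orthogonal, $(1,1)=1$, and $(E_{i,k}R,R')=(R,E^*_{i,k}R')$. For $R,R'\in\U_\beta$ and small real $q>0$ it is given by
\begin{equation}\label{planch}
(R,R')=\sum_\lambda\frac1{|W_\lambda|}\int_{|w_p|=1}F_\lambda(R)(w^{-1})\,F_\lambda(R')(w)\,\rho_\lambda(w)\,dw,
\end{equation}
where $\lambda$ runs over the shapes of weight $\beta$ and $dw$ is the Haar measure of mass one. In particular the form is symmetric and positive definite.
\end{thm}

\begin{proof}
The integrals make sense by Corollary \ref{poles}, and they do not depend on $\prec$ by \eqref{swap}. The shape with all lengths equal to $1$ already gives a positive definite form. It suffices to prove the adjunction for the right-hand side of \eqref{planch}, since uniqueness and rationality in $q$ then follow by induction on $\beta$.

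Take $i$ as the first colour, and write $F,F'$ for $F(R),F(R')$. Let $\lambda^+$ be $\lambda$ with an additional string of colour $i$ and length $1$, whose variable is $z$. By \eqref{tele},
\[
F_\lambda(E^*_{i,k}R')=\oint_{|z|\gg1}z^{-k}F'_{\lambda^+}(z,w)\prod_{i_p=i}\frac{1-q_i^{l_p-1}w_p/z}{1-q_i^{-l_p-1}w_p/z}\ \frac{dz}{2\pi\sqrt{-1}\,z}.
\]
For generic $w$ in the unit torus, shrink the contour to $|z|=1$. By Corollary \ref{poles}, $F'_{\lambda^+}$ has no pole in $|z|\geq1$. So we only cross the simple poles $z=q_i^{-l_p-1}w_p$. At such a pole, $z$ and $p$ form one string of length $l_p+1$, with variable $u=q_i^{-1}w_p$.

Multiply by $F_\lambda(w^{-1})\rho_\lambda$. The integrand on $|z|=1$ and each residue then take the form
\begin{equation}\label{term}
\Big(z^{-k}\prod_{i_b=i}\zeta(z_b,z)\,F_\lambda(w^{-1})\Big)F'_\mu\,\rho_\mu,
\end{equation}
where $\mu$ is $\lambda^+$, or $\lambda$ with $p$ lengthened. For $\lambda^+$ this is the definition of $\rho_\mu$. For a residue, with $l=l_p$, the factor indexed by $p$ contributes $1-q_i^{2l}$, and we use in addition
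\[
1-q_i^{2l}=\frac{\gamma_{l+1}}{\gamma_l}\cdot\frac{1-q_i^{-2l-2}}{1-q_i^{-2}}=\frac{\gamma_{l+1}}{\gamma_l}\prod_{b\in p}\zeta(z_b,z).
\]

The residue is integrated over $|u|=q_i^{-1}$. We claim that this contour can be moved to $|u|=1$. Along the way $|u|\geq1$ and $|w_p^{-1}|\geq1$, so $F'_\mu$ and $F_\lambda(w^{-1})$ are regular by Corollary \ref{poles}. Another string $p'$ of colour $i$ contributes, up to a constant and with $y=w_{p'}/w_p$,
\[
\frac{\theta_{|l-l'|}(y)}{\theta_{l+l'}(y)}\cdot\frac{1-q_i^{l+l'}y}{1-q_i^{l-l'}y}.
\]
This is a Laurent polynomial divided by $1-q_i^{l+l'}w_p/w_{p'}$, which does not vanish for $|w_p|\leq1$. The claim follows.

Since $\zeta(z_b,z)=\zeta(z^{-1},z_b^{-1})$, the bracket in \eqref{term} is the summand of \eqref{pieri} indexed by the new or lengthened string, evaluated at the inverse variables. Finally, a sum over shapes with weights $1/|W_\lambda|$ is a sum over ordered lists of $n$ strings with weights $1/n!$, for all $n$. Lengthening a marked string is a bijection on marked lists, and a new string can be inserted in $n+1$ places. So the weights agree, and the terms \eqref{term} add up to $(E_{i,k}R,R')$.
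\end{proof}

\section{The loop crystal}

\subsection{Loop crystal operators}
A \emph{rigged configuration} $\nu$ is a finite multiset of strings $p$, each with an arbitrary integer $J_p$, its rigging. Let $\B$ be the set of all rigged configurations.

Fix $i\in I$ and $k\in\Zz$. The \emph{level} of a string of colour $i$ is $J_p+kl_p$. We adjoin to $\nu$ an empty string of colour $i$, with length, rigging and level $0$, for which $N=0$. Define $\eps_{i,k}(\nu)\in\Nn$ by requiring that $-\eps_{i,k}(\nu)$ be the lowest level.

To \emph{lengthen} a string $p$ of colour $i$ and length $l\geq0$ means to do the following:
\begin{enumerate}
\item replace $p$ by the string $p^+$ of length $l+1$ and rigging $J_p-k-1$, so that its level drops by $1$;
\item subtract $2$ from the rigging of every other string of colour $i$ and length greater than $l$;
\item add $N(p^+,p')-N(p,p')$ to the rigging of every string $p'$ of another colour.
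\end{enumerate}

\noindent\textbf{Definition}: $\te_{i,k}\nu$ is obtained by lengthening a longest string among those of lowest level. The set $\B$, with its weight map and the maps $\te_{i,k}$ and $\eps_{i,k}$, is the \emph{loop crystal} of $\Lie$.

\smallskip
In the rest of this section we write $\te$, $\eps$, $E$ for $\te_{i,k}$, $\eps_{i,k}$, $E_{i,k}$.

\begin{lem}\label{inverse}
The map $\te$ is injective, and $\eps(\te\nu)=\eps(\nu)+1$. Suppose that $\eps(\nu')\geq1$, and let $l_0$ be the smallest length of a string of lowest level in $\nu'$. If $l_0\geq2$ or $\eps(\nu')=1$, then $\nu'$ is in the image of $\te$.
\end{lem}

\begin{proof}
In $\te\nu$ the string $p^+$ has level $-\eps(\nu)-1$. Shorter strings have higher levels, and no string has a lower one. So $p^+$ is a shortest string of lowest level, and $\nu$ can be recovered.

Conversely, undo (1)--(3) on a string of $\nu'$ of length $l_0$ and lowest level. This is possible under either hypothesis. The shortened string has level $1-\eps(\nu')$, no string has a lower level, and longer strings have higher levels. So $\te$ sends the result to $\nu'$.
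\end{proof}

\subsection{}
Let $H=\bigoplus_\lambda\Qq[w_p^{\pm1}]^{W_\lambda}$. The $\lambda$-component has a basis of \emph{Schur functions}, by which we mean the irreducible characters of the product of general linear groups with Weyl group $W_\lambda$. We declare this basis orthonormal. For $\nu\in\B$ put
\begin{equation}\label{kappa}
\kappa_p=-J_p-\sum_{i_{p'}=i_p}\min(l_p,l_{p'})+\sum_{i_{p'}\prec i_p}N(p,p'),
\end{equation}
where the first sum includes $p'=p$. Let $s_\nu$ be the Schur function whose highest weight consists of the $\kappa_p$, arranged decreasingly among alike strings. Each Schur function is $s_\nu$ for exactly one $\nu$.

Let $n_i(\lambda)$ be the sum of $\min(l_p,l_{p'})$ over the unordered pairs of strings of colour $i$. For $R\in\U_\beta$ put
\[
\Phi_\lambda(R)=F_\lambda(R)\prod_iq_i^{\beta_i(\beta_i-1)/2}(-q_i)^{n_i(\lambda)}.
\]
By Corollary \ref{poles}, expansion in powers of $q$ gives an injective map $\Phi=(\Phi_\lambda):\U\to H((q))$. We call \emph{order} and \emph{leading term} of $R$ those of the series $\Phi(R)$. By \eqref{pair},
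\[
\rho_\lambda=\prod_iq_i^{\beta_i(\beta_i-1)+2n_i(\lambda)}\cdot\Big(\prod_{p\neq p'\text{ alike}}(1-w_p/w_{p'})+O(q)\Big).
\]
So Theorem \ref{plancherel} and Weyl's integration formula show that $(R,R)$ has order $2\ord R$. Therefore
\[
L:=\{R\in\U\mid(R,R)\in A\}=\Phi^{-1}(H[[q]]),
\]
and $\Phi$ induces an isometric embedding $L/qL\hookrightarrow H$. By \eqref{swap} and \eqref{kappa}, the property $\Phi(R)\in\pm s_\nu+qH[[q]]$ does not depend on the order $\prec$.

\subsection{}
We let $\te$ act linearly on $H$ by $\te s_\nu=s_{\te\nu}$.

\begin{prop}\label{limit}
Let $i$ be the first colour. There is a linear map $T:H\to H$ with the following properties.
\begin{enumerate}
\item $Ts_\nu-s_\nu$ is a combination of $s_{\nu'}$ with $\eps(\nu')=\eps(\nu)+1$.
\item If $\Phi(R)=\sum c_\nu s_\nu\neq0$, and $\sum c_\nu q_i^{-\eps(\nu)}s_\nu$ has order $n$ and leading term $y$, then $ER$ has order $n$ and leading term $\te Ty$.
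\end{enumerate}
\end{prop}

\begin{proof}
By Corollary \ref{poles}, the exponents in $\Phi(R)$ of the variables of colour $i$ are bounded above. So $\eps$ is bounded on the $\nu$ with $c_\nu\neq0$, and \eqref{pieri} can be applied to the series term by term. We compute its effect on one $s_\nu$.

Consider a summand of \eqref{pieri} in which $p$ grows from length $l$ to $l+1$. Put $x=w_{p'}/w_p$. To leading order in $q$, the factor indexed by $p'$ is
\[
q_i^{-2l'}\quad(l'\leq l),\qquad -q_i^{-l-l'-1}\frac{x}{1-x}\quad(l'=l+1),\qquad -q_i^{-l-l'-1}x\quad(l'>l+1).
\]
The fraction before the product is $q_i^{-2l}$ to leading order. Passing from $F$ to $\Phi$ multiplies the summand by $q_i^{\,l+\sum l'}(-q_i)^{\#\{p'\neq p\,\mid\,l'>l\}}$. The substitution $w_p\mapsto q_i^{-1}w_p$ selects the highest power $w_p^\kappa$ in $s_\nu$ and contributes $q_i^{-\kappa}$. This power belongs to a string of $\nu$ with the smallest rigging $J$ among those of length $l$. Its coefficient is the Schur function obtained by deleting $\kappa$ from the highest weight. (For $l=0$ read $\kappa=J=0$.) The total exponent of $q_i$ is
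\[
kl-\kappa-l-\sum_{p'\neq p}\min(l,l')=J+kl,
\]
and the signs cancel. So the leading term of the summand is this deleted Schur function times
\[
q_i^{J+kl}\,w_p^{\kappa+k}\prod_{l'>l}\frac{w_{p'}}{w_p}\prod_{l'=l+1}\frac1{1-w_{p'}/w_p}.
\]

Only the lengths $l$ at which the lowest level $-\eps(\nu)$ is attained matter. For such an $l$, sum over the choices of $p$ among the strings of length $l+1$. By Weyl's character formula we get the Schur function for the following weight. The entry $\kappa+k-\#\{p'\neq p\mid l'>l\}$ is placed first among the strings of length $l+1$, and the entries of all other strings of colour $i$ and length greater than $l$ are raised by $1$. By \eqref{kappa}, these are the entries of the configuration $\nu^{(l)}$ obtained by lengthening our string.

If no string of $\nu$ of length $l+1$ has level $-\eps(\nu)$, this weight is dominant and we get $s_{\nu^{(l)}}$. Otherwise its first entry is one less than the second, and the sum vanishes. Hence $s_\nu$ is sent to
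\[
q_i^{-\eps(\nu)}\Big(\sum_ls_{\nu^{(l)}}+O(q)\Big),
\]
where the sum is over the $l$ such that the lowest level is attained at length $l$ but not at length $l+1$.

The largest such $l$ gives $\te\nu$. For any other one, $\nu^{(l)}$ has lowest level $-\eps(\nu)-2$, attained only at lengths $\geq l+2$. By Lemma \ref{inverse} it equals $\te\nu'$ with $\eps(\nu')=\eps(\nu)+1$. This defines $T$ satisfying (1). Then $\te T$ is injective, and (2) follows.
\end{proof}

\begin{cor}\label{lift}
Let $i$ be the first colour, let $\Phi(R)\in s_\nu+qH[[q]]$, and put $\eps=\eps(\nu)$. Let $H'$ be the span of the $s_{\nu'}$ with $\eps(\nu')>\eps+1$. Then either $q_i^\eps ER$ has order $0$ and leading term in $s_{\te\nu}+H'$, or it has negative order and leading term in $H'$.
\end{cor}

\begin{proof}
In $\sum c_{\nu'}q_i^{\eps-\eps(\nu')}s_{\nu'}$ the coefficient of $s_\nu$ is $1+O(q)$, and the other coefficients with $\eps(\nu')\leq\eps$ are $O(q)$. Apply the proposition.
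\end{proof}

\section{The loop global basis}\label{secglobal}

\subsection{}
Put $[\lambda]!=\prod_p[l_p]_{i_p}!$ and define the integral form
\[
\U_\Zz=\{R\in\U\mid r_\lambda\in[\lambda]!\,\Zz[q^{\pm1}][w^{\pm1}]\text{ for all }\lambda\}.
\]
It is stable under the bar involution and $\sigma$. It is stable under $E_{i,k}$ by Gauss's lemma, because in \eqref{pieri} a string growing to length $l+1$ brings the factor $[l+1]_i$.

\begin{thm}\label{global}
For each $\nu\in\B$ there is a unique $G(\nu)\in\U_\Zz$ with
\[
\overline{G(\nu)}=G(\nu),\qquad\Phi(G(\nu))\in s_\nu+qH[[q]].
\]
These elements form a basis of $\U$ over $K$, of $L$ over $A$, and of $\U_\Zz$ over $\Zz[q^{\pm1}]$. We have $(G(\nu),G(\nu'))\in\delta_{\nu\nu'}+qA$, and
\[
\{\pm G(\nu)\}=\{R\in\U_\Zz\mid\overline R=R,\ (R,R)\in1+qA\}.
\]
\end{thm}

In particular $L/qL\simeq H$, and $G(\nu)$ depends on $\prec$ only through a sign. The proof has two steps. We first construct elements with a prescribed top specialization, and then we correct them.

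\subsection{}
A shape is a partition for each colour. Write $\mu\leq\lambda$ if this inequality holds in the lexicographic order for every colour. For two strings of equal colour and lengths $l,l'$ put
\[
D_{pp'}=\{|l-l'|+2,\ |l-l'|+4,\ \ldots,\ l+l'\}.
\]
This set has $\min(l,l')$ elements, whose sum is $ll'+\min(l,l')$. Define
\begin{multline*}
\Gamma_\lambda=[\lambda]!\prod_{i_p\prec i_{p'}}\ \prod_{e\in\Zz}(w_{p'}-q^ew_p)^{m(|e|+h)}\\
\times\prod_i\ \prod_{\{p,p'\}\text{ of colour }i}\ \prod_{n\in D_{pp'}}(w_{p'}-q_i^nw_p)(w_{p'}-q_i^{-n}w_p),
\end{multline*}
where $m$ and $h$ depend on $p,p'$ as in Proposition \ref{wheel}. This polynomial is invariant under $W_\lambda$ and under $q\mapsto q^{-1}$.

\begin{prop}\label{gordon}
(1) Let $R\in\U$, and let $\lambda$ be maximal with $r_\lambda\neq0$. Then $r_\lambda=\Gamma_\lambda f$ with $f\in K[w^{\pm1}]^{W_\lambda}$. If $R\in\U_\Zz$, then $f$ has coefficients in $\Zz[q^{\pm1}]$.

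(2) For each shape $\lambda$ and each Schur function $f$ there is $R\in\U_\Zz$ such that $r_\lambda=\Gamma_\lambda f$, and $r_\mu=0$ unless $\mu\leq\lambda$.

(3) In (2), suppose that $\deg_{w_p}(\Gamma_\lambda f)\leq Ml_p$ for all strings of a given colour $i$, where $M\in\Zz$. Then we can choose $r$ of degree at most $M$ in each variable of colour $i$.
\end{prop}

\begin{proof}
If $w_{p'}=q_i^{\pm n}w_p$ with $n\in D_{pp'}$, the variables of $p$ and $p'$ regroup into strings of lengths $(l+l'\pm n)/2$. This gives a larger shape, so $r_\lambda$ vanishes there. With Proposition \ref{wheel} and Gauss's lemma this proves (1).

For (2), label the variables by the pairs $a=(p,s)$ with $p\in\lambda$ and $s\in S_p$. Choose distinct numbers $\eta_p\in(0,1)$ and put $\tau_a=\eta_p-s$. Define
\[
Q=\prod_{\substack{a\neq b\\ \tau_b-\tau_a+c_{ab}>0}}(z_a-q^{-c_{ab}}z_b),\qquad r=\Sym(PQ/\Delta),
\]
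where the product is over ordered pairs and $P$ is a signed Laurent monomial in $q$ and the $z_a$, to be chosen.

\emph{The polynomial $r$ comes from $\U$.} By \eqref{numer} it suffices to show that $Q$ lies in the ideal of $K[z^{\pm1}]$ generated by all the $Q_<$. We check this locally at each point $z$ of the torus over an algebraic closure of $K$. Extend the $q$-adic valuation to this field, and let $v_a$ be the valuation of $z_a$. Order the labels by increasing $\tau_a+v_a$, and in case of a tie by decreasing $v_a$.

Suppose that $a<b$ and that $z_a-q^{-c_{ab}}z_b$ vanishes at our point. Then $v_b-v_a=c_{ab}$, so $\tau_b-\tau_a+c_{ab}\geq0$. Equality would be a tie. It would also force $a$ and $b$ to lie in one string, so that $v_b>v_a$, contradicting $a<b$. Hence this factor occurs in $Q$. So $Q_<$ divides $Q$ in the local ring.

\emph{Vanishing.} A term of $r_\mu$ corresponds to an arrangement of the labels in chains, one for each string of $\mu$, where consecutive labels $a,b$ of a chain of colour $i$ satisfy $z_b=q_i^2z_a$. The term vanishes unless $\tau_b\leq\tau_a-2d_i$ at each step. So in a nonzero term $s$ increases by at least $2d_i$ at each step, and $\eta$ does not increase when $s$ increases by exactly $2d_i$.

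Let $l$ be the greatest length of colour $i$ in $\lambda$. No chain of this colour is longer than $l$. A chain of length $l$ starts at the first label of a string of length $l$ and ends at the last label of such a string, and $\eta$ does not increase along it. So there are at most as many such chains as strings of length $l$. If the numbers are equal, the sums of $\eta$ over their starts and over their ends agree. Then $\eta$ is constant on each of these chains, so they are strings of $\lambda$. Removing them and repeating, we find that $\mu\leq\lambda$. We also find that for $\mu=\lambda$ only the terms indexed by $W_\lambda$ survive.

\emph{Integrality.} In a nonzero term, let $a$ precede $b$ in one chain. Then $Q$ contains the factor indexed by $(b,a)$ and not the one indexed by $(a,b)$. So the pairs inside a chain of length $l$ contribute $\pm\prod\zeta_{ba}$ to $Q/\Delta$. By \eqref{tele} this is $[l]_i!$ up to a unit of $\Zz[q^{\pm1}]$. Up to units, the remaining denominators have the form $w_p-q^ew_{p'}$. Gauss's lemma gives $R\in\U_\Zz$.

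\emph{The value of $r_\lambda$.} Consider the term $z_{(p,s)}=q^sw_p$. Let $p,p'$ have colours $i,j$, with $\eta_p<\eta_{p'}$, and let $a\in p$, $b\in p'$. A factor indexed by $(a,b)$ which vanishes at $w_{p'}=q^ew_p$ occurs in $Q$ exactly when $e\geq0$. For a factor indexed by $(b,a)$ the condition is $e<0$. So $Q$ vanishes there to order $m(|e|-c_{ij})$. For $i\neq j$ this is the exponent in $\Gamma_\lambda$.

For $i=j$, the order of $Q/\Delta$ is $m(|e|-2d_i)-m(e)$. It equals $1$ if $|e|\in d_iD_{pp'}$, equals $-1$ if $e=0$ and $l_p=l_{p'}$, and is $0$ otherwise. Thus, up to a unit, our term is $P\,\Gamma_\lambda/V$, where $V$ is the product of the Vandermonde determinants of the classes of alike strings. By Weyl's character formula we can choose $P$ so that the sum over $W_\lambda$ is $\Gamma_\lambda f$. This proves (2).

With this choice, the degree of our term in $w_p$ is at most that of $\Gamma_\lambda f$. It equals $\sum_{a\in p}\deg_{z_a}(PQ/\Delta)$, since each pair inside $p$ gives one factor of $Q$ and one of $\Delta$. The exponents of $P$ can be redistributed freely along each string, at the cost of a power of $q$. This gives (3).
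\end{proof}

\subsection{}
Suppose that $r_\lambda=\Gamma_\lambda f$. Cancelling as in Corollary \ref{poles}, we find that $\Phi_\lambda$ is $u_\lambda f$ times a signed $W_\lambda$-invariant monomial in the $w_p$, where
\begin{multline}\label{unit}
u_\lambda=\prod_pq_{i_p}^{l_p(l_p-1)/2}[l_p]_{i_p}!\ \prod_{\substack{\{p,p'\}\\ i_p=i_{p'}}}\ \prod_{n\in D_{pp'}}\theta_n(w_{p'}/w_p)\\
\times\prod_{i_p\prec i_{p'}}\ \prod_{e>0}(1-q^ew_{p'}/w_p)^{m(e+h)-m(e-h)}.
\end{multline}
Let us check that no power of $q$ is left over. For colour $i$ we have
\[
\sum_p\frac{l_p(l_p-1)}2+\sum_{\{p,p'\}}\ \sum_{n\in D_{pp'}}n=\frac{\beta_i(\beta_i-1)}2+n_i(\lambda).
\]
A pair of strings of distinct colours contributes the same order, namely $-\sum_{e>0}e\,m(e+h)$, to $\Gamma_\lambda$ and to the denominator of $F_\lambda$.

Note that $u_\lambda\in1+q\Zz[w^{\pm1}][[q]]$. For $\nu$ of shape $\lambda$, let $f_\nu$ be the signed Schur function such that $r_\lambda=\Gamma_\lambda f_\nu$ means $\Phi_\lambda=u_\lambda s_\nu$.

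\begin{proof}[Proof of Theorem \ref{global}]
We construct $G(\nu)$ by induction on its shape $\lambda$, with the additional properties
\begin{equation}\label{triang}
r_\lambda(G(\nu))=\Gamma_\lambda f_\nu,\qquad r_\mu(G(\nu))=0\ \text{ unless }\mu\leq\lambda.
\end{equation}
By Proposition \ref{gordon}(1), the $G(\nu')$ of shapes $<\lambda$ form a basis of the module of elements of $\U_\Zz$ such that $r_\mu=0$ unless $\mu<\lambda$.

Proposition \ref{gordon}(2) gives $R\in\U_\Zz$ satisfying \eqref{triang}. Since $\Gamma_\lambda f_\nu$ is bar-invariant, $R-\overline R$ is a combination of these $G(\nu')$. Its coefficients change sign under the bar involution, so they can be written $a_{\nu'}-\overline{a_{\nu'}}$ with $a_{\nu'}\in\Zz[q]$. After subtracting $\sum a_{\nu'}G(\nu')$ we have $\overline R=R$.

Now treat the shapes $\mu<\lambda$ one at a time, larger shapes first. Write $\Phi_\mu(R)=\sum c_{\nu'}u_\mu s_{\nu'}$, where the $c_{\nu'}\in\Zz((q))$ tend to $0$. Let $c'_{\nu'}$ be the bar-invariant Laurent polynomial congruent to $c_{\nu'}$ modulo $q\Zz[[q]]$. Almost all of these vanish. Subtracting $\sum c'_{\nu'}G(\nu')$ makes $\Phi_\mu(R)=O(q)$, and does not affect the shapes already treated. At the end we obtain $G(\nu)$.

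By \eqref{triang} and Proposition \ref{gordon}(1), the $G(\nu)$ form a basis of $\U$ and of $\U_\Zz$. Their leading terms are orthonormal, so they are almost orthonormal and form a basis of $L$. A bar-invariant element of $\U_\Zz\cap L$ therefore has integer coordinates in this basis. This gives the uniqueness and the last assertion.
\end{proof}

\section{Crystal structure of the global basis}\label{secmain}

\subsection{}
For $i\in I$, $k\in\Zz$ and $n\in\Nn$, let $\U^{i,k}_n$ be the space of $R\in\U$ such that
\begin{equation}\label{growth}
\deg_{w_p}F_\lambda\leq(k-1)l_p+n
\end{equation}
for every shape $\lambda$ and every string $p\in\lambda$ of colour $i$. Here the degree of a rational function is its order of growth at infinity. If $\beta'$ is the number of variables of colours other than $i$, the condition reads $\deg_{w_p}r_\lambda\leq(k-1+\beta')l_p+n$. So this filtration is bar-invariant and independent of $\prec$. It plays the role of the filtration of $U_q^+(\Lie)$ by the kernels of the powers of Kashiwara's derivations. We can now state the main theorem.

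\begin{thm}\label{main}
Let $i\in I$ and $k\in\Zz$.

(1) The $G(\nu)$ with $\eps_{i,k}(\nu)\leq n$ form a basis of $\U^{i,k}_n$.

(2) If $\eps_{i,k}(\nu)=n$, then
\[
q_i^{\,n}\,e_{i,k}\,G(\nu)\ \in\ \pm G(\te_{i,k}\nu)+\sum_{\eps_{i,k}(\nu')\leq n+1}q\Zz[q]\,G(\nu').
\]
The sign is $+$ if $i$ is the first colour.
\end{thm}

We take $i$ as the first colour and write $\eps=\eps_{i,k}$. We first treat $n=0$, and then reduce to this case by enlarging the Dynkin diagram.

The factor $u_\lambda$ of \eqref{unit} has degree $\sum_{p'\neq p}\min(l_p,l_{p'})$ in a variable $w_p$ of colour $i$, the sum being over strings of colour $i$. By \eqref{kappa}, the degree of $u_\lambda s_\nu$ in $w_p$ is therefore $-J-l_p$, where $J$ is the smallest rigging of a string of $\nu$ with the same colour and length as $p$. The top coefficients in $w_p$ of distinct Schur functions of equal degree are linearly independent. Hence:
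\begin{equation}\label{top}
\textstyle u_\lambda\sum c_\nu s_\nu\text{ satisfies \eqref{growth}}\iff\eps(\nu)\leq n\text{ whenever }c_\nu\neq0.
\end{equation}

\begin{lem}\label{zero}
If $\eps(\nu)=0$, then $G(\nu)\in\U^{i,k}_0$.
\end{lem}

\begin{proof}
An element $R$ lies in $\U_0^{i,k}$ if and only if $r$ has degree at most $k-1+\beta'$ in each variable $z$ of colour $i$, that is, $R=O(z^{k-1})$. In that case only one term of the shuffle sum $E_{i,k}R$ reaches degree $k$ in $z$, and $E_{i,k}^*E_{i,k}R=R$. Thus $E_{i,k}R$ and $R$ have the same norm, hence the same order. By Proposition \ref{limit}, the leading term of $R$ only involves $s_{\nu'}$ with $\eps(\nu')=0$.

We argue by induction on the shape of $\nu$. By \eqref{top} and Proposition \ref{gordon}(3), the space $\U_0^{i,k}$ contains an element
\[
R=G(\nu)+\sum c_{\nu'}G(\nu'),\qquad c_{\nu'}\in\Zz[q^{\pm1}],
\]
where the $\nu'$ have smaller shapes. By induction we may remove the terms with $\eps(\nu')=0$. If some $c_{\nu'}\neq0$ remains, then $c_{\nu'}$ or $\overline{c_{\nu'}}$ has order $\leq0$. So the leading term of $R$ or of $\overline R$ involves a configuration with $\eps>0$. This is impossible, since both lie in $\U_0^{i,k}$.
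\end{proof}

\begin{lem}\label{framing}
If $\eps(\nu)\leq n$, then $G(\nu)\in\U^{i,k}_n$.
\end{lem}

\begin{proof}
Add vertices $j_1,\ldots,j_n$ to $I$, each joined only to $i$, with $d_{j_t}=d_i$ and $c_{ij_t}=-d_i$. Condition $(*)$ still holds, so everything proved so far applies to the larger algebra. Put $\nu_0=\nu$ and $\nu_t=\te_{j_t,0}\nu_{t-1}$. Each step adds a string of colour $j_t$, length $1$ and rigging $-1$, and raises all riggings of colour $i$ by $1$. So $\eps_{j_t,1}(\nu_t)=0$ and $\eps_{i,k}(\nu_n)=0$.

Let $y_t$ be the variable of colour $j_t$. By Lemma \ref{zero}, $G(\nu_t)$ is bounded as $y_t\to\infty$. Its limit is $E^*_{j_t,0}G(\nu_t)\in\U$. The numerator of the limit is, up to sign, the coefficient of the highest allowed power of $y_t$ in $r(G(\nu_t))$. So the limit is bar-invariant and integral.

Take $j_t$ as the first colour for a moment. Then $\Phi(G(\nu_t))$ contains no positive power of $y_t$, passing to the limit extracts the coefficient of $y_t^0$, and $s_{\nu_t}=y_t^0s_{\nu_{t-1}}$. By Theorem \ref{global} the limit is $\pm G(\nu_{t-1})$. Thus $r(G(\nu))$ is obtained from $\tilde r=r(G(\nu_n))$ by taking these highest coefficients in $y_n,\ldots,y_1$ successively.

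Specialize the original variables to a shape $\lambda$, and let $p\in\lambda$ have colour $i$ and length $l$. By Lemma \ref{zero}, the specialization of $\tilde r$ has degree at most $(k-1+\beta'+n)l$ in $w_p$. By Proposition \ref{wheel} it is divisible, for each $t$, by $l-1$ factors $y_t-q^ew_p$. The quotient has degree at most $(k-1+\beta')l+n$ in $w_p$. These factors are monic in $y_t$, so $\pm r_\lambda(G(\nu))$ is a coefficient of the quotient with respect to the $y_t$. It therefore satisfies the same bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R\in\U_n^{i,k}$. By Lemma \ref{framing} we may subtract from $R$ its components $G(\nu)$ with $\eps(\nu)\leq n$. If anything is left, consider a maximal shape occurring in it. Then \eqref{triang} and \eqref{top} give a contradiction. This proves (1).

Apart from $w_p^k$, the coefficients in \eqref{pieri} have degree $0$ in every variable. Hence $E_{i,k}\U_n^{i,k}\subseteq\U_{n+1}^{i,k}$. By (1), the element $q_i^ne_{i,k}G(\nu)$ is a $\Zz[q^{\pm1}]$-combination of $G(\nu')$ with $\eps(\nu')\leq n+1$. So its leading term has no component in the space $H'$ of Corollary \ref{lift}. By that corollary it has order $0$ and leading term $s_{\te_{i,k}\nu}$. This is (2).
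\end{proof}

For example, let $\Lie=sl_2$ and denote a rigged string by $(l,J)$. Then $e_k=G\{(1,-k-1)\}$, and
\begin{align*}
qe_0e_0&=q+q^{-1}=G\{(2,-2)\},\\
e_1e_0=q^2e_0e_1&=z_1+z_2=G\{(2,-3)\},\\
e_2e_0&=(z_1-q^2z_2)(z_1-q^{-2}z_2)+q\,(q+q^{-1})z_1z_2\\
&=G\{(1,-3),(1,-3)\}+q\,G\{(2,-4)\}.
\end{align*}

\subsection{Properties of the loop crystal}
The first property is the analogue of the connectedness result of \cite{P1}.

\begin{prop}
Every element of $\B$ is obtained from the empty configuration by a sequence of operators $\te_{i,k}$.
\end{prop}

\begin{proof}
Let $\nu$ contain a string of colour $i$. If some string of this colour has length at least $2$, take $k\ll0$, so that only the longest strings can have the lowest level. Otherwise choose $k$ with $\eps_{i,k}(\nu)=1$. In both cases $\nu$ is in the image of $\te_{i,k}$ by Lemma \ref{inverse}. Now use induction on the weight.
\end{proof}

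\begin{prop}
The $e_{i,0}$ generate a copy of $U_q^+(\Lie)$ in $\U$. This inclusion identifies Kashiwara's crystal $B(\infty)$, up to signs, with the subset of $\B$ generated from the empty configuration by the $\te_{i,0}$. The operators adding $\alpha_i$ and the functions $\eps_i$ of $B(\infty)$ become $\te_{i,0}$ and $\eps_{i,0}$.
\end{prop}

\begin{proof}
Elements $R$ of this subalgebra are bounded at infinity in each variable. So the shuffle formula gives
\[
E^*_{i,0}(e_{j,0}R)=\delta_{ij}R+q^{-c_{ij}}e_{j,0}E^*_{i,0}R.
\]
This is the recursion defining Kashiwara's form (\cite[\S3.4]{Ka}), whose radical in the free algebra is the ideal of quantum Serre relations. Since our form is definite, the subalgebra is $U_q^+(\Lie)$.

Write $\te_i$ for the operator of $B(\infty)$ adding $\alpha_i$. By \cite{Ka}, the crystal lattice of $U_q^+(\Lie)$ is its intersection with $L$, and $B(\infty)$ is orthonormal. An element $b$ with $\eps_i(b)=n$ has a lift $R=e_{i,0}^{(n)}R_0$ with $E_{i,0}^*R_0=0$, and then $q_i^ne_{i,0}R$ is a lift of $\te_ib$.

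We prove by induction on the weight of $b$ that $b=\pm s_\nu$ for some $\nu$, and that $\eps_i(b)=\eps_{i,0}(\nu)$ and $\te_ib=\pm s_{\te_{i,0}\nu}$ for all $i$. The first claim follows from the third one in smaller weights. So does the second when $n=\eps_i(b)>0$, by Lemma \ref{inverse}. When $n=0$ it holds because Corollary \ref{lift} gives $\eps_{i,0}(\nu)\leq n$. Now the same corollary gives $\te_ib\in\pm s_{\te_{i,0}\nu}+H'$. As $\te_ib$ has norm $1$, its component in $H'$ is zero.
\end{proof}

Define the \emph{vacancy number} of a string $p$ in a shape by
\[
P_p=\sum_{i_{p'}\neq i_p}N(p,p')-2\sum_{i_{p'}=i_p}\min(l_p,l_{p'}).
\]
Let $\sigma\nu$ be obtained from $\nu$ by replacing each $J_p$ with $P_p-J_p$. For $B(\infty)$, this description of the $*$-involution is due to \cite{SS2}.

\begin{prop}
(1) We have $\sigma G(\nu)=\pm G(\sigma\nu)$.

(2) For $(\omega_i)\in\Nn^I$, the space $\bigcap_i\big(\U^{i,0}_0\cap\sigma\U^{i,0}_{\omega_i}\big)$ has as a basis the $G(\nu)$ such that $0\leq J_p\leq P_p+\omega_{i_p}$ for all strings $p$ of $\nu$.
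\end{prop}

\begin{proof}
The series $\Phi(\sigma R)$ is obtained from $\Phi(R)$, computed for the opposite order on $I$, by inverting the $w_p$. By \eqref{kappa} this sends $s_\nu$ to $s_{\sigma\nu}$. So (1) follows from the uniqueness in Theorem \ref{global}. Then (2) follows from Theorem \ref{main}(1).
\end{proof}

Since $\sigma$ is an antiautomorphism sending $e_{i,k}$ to $e_{i,-k}$, part (1) also gives the crystal for right multiplication. The spaces in (2) have finite-dimensional weight spaces. For simply laced $\Lie$ their bases are cut out by the inequalities which underlie the fermionic formula of \cite{KR} for tensor products of fundamental modules.

\subsection{Remaining questions}
We expect our basis to agree with that of \cite{C} for simply laced $\Lie$, and to be dual to the restriction to vector bundles of that of \cite{Sc} for $sl_2$. We have not proved these comparisons, nor any positivity of the structure constants. The operators of \cite{P1} involve torsion sheaves, so a comparison with them would require adding the loop Cartan part to $\U$. Finally, we do not know what replaces Theorem \ref{plancherel} when $(*)$ fails.

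\end{document}
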